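\documentclass[12pt,a4paper]{article}
\usepackage{a4,amsmath,amssymb,amsthm,cite}
\allowdisplaybreaks[4]
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\B{\mathcal B}
\newcommand\Lo{\mathcal L}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\eps{\varepsilon}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title{Construction of the real Grosse--Wulkenhaar model\\ on four-dimensional Moyal space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the ultraviolet cut-off from the real self-dual $\Phi^4$-model on
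four-dimensional Moyal space at finite noncommutativity. For every coupling
$0<\lambda<1/\pi$ and every sufficiently large renormalized mass, the measures
and all their moments converge after mass and wave function renormalization.
The limit is not Gaussian. The wave function renormalization diverges with
the exponent $\arcsin(\pi\lambda)/\pi$ known from the planar sector.
\end{abstract}

\section{Introduction}

In four dimensions the scaling limits of the lattice $\phi^4$-model are
Gaussian \cite{ADC}. On Moyal space a different answer has been expected for
twenty years. Grosse and Wulkenhaar \cite{GW05} showed that the quartic model
with a harmonic oscillator propagator is renormalizable to all orders. At the
self-dual frequency \cite{LS} its action, for a real field $\Phi$ and
noncommutativity $\theta>0$, is
\begin{equation}\label{action}
S[\Phi]=\frac1{64\pi^2}\int_{\R^4}\Big(\frac Z2\,\Phi\big(-\Delta+4\theta^{-2}|x|^2
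+m_0^2\big)\Phi+\frac{\lambda Z^2}4\,\Phi\star\Phi\star\Phi\star\Phi\Big)dx\;,
\end{equation}
and its $\beta$-function vanishes to all orders \cite{DGMR}. This led to the
conjecture that the measure $e^{-S[\Phi]}d\Phi$ can be constructed
non-perturbatively. The conjecture motivates the spectral geometry of Gayral
and Wulkenhaar \cite{GayW}; see \cite{SWW} for a recent account.

Two kinds of results are known. In two dimensions, where the model is
super-renormalizable, it was constructed by Wang \cite{Wang} and by Song, Weber
and Wulkenhaar \cite{SWW}. In four dimensions the planar sector, which is the
limit $\theta\to\infty$, was solved in \cite{GW14,GHW1,GHW2}. It is governed by
the exponent
\[
\alpha:=\tfrac1\pi\arcsin(\pi\lambda)\;.
\]
At finite $\theta$ the planar solution is only the first term of a formal genus
expansion.

In this article we construct the four-dimensional measure at finite $\theta$.
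We keep the first $\Lambda$ energy levels in the matrix basis, fix
$0<\lambda<1/\pi$, and fix a renormalized mass parameter
$\mu\geq C_0/(1-\pi\lambda)$, where $C_0$ is an absolute constant. For a bare
mass $m_0^2\asymp-\Lambda$ given by an algebraic system, and for
$Z=\Lambda^{\alpha+o(1)}$, the field converges in law in $\mathcal S'(\R^4)$ as
$\Lambda\to\infty$, together with all Schwinger functions. No subsequence is
taken. In the limit the matrix coefficients satisfy
$\E\exp|\Phi_{ab}|^p<\infty$ for $p<2/(1-\alpha)$, and $\Phi_{11}$ is not
constant. Hence the limit is not Gaussian. This is Theorem~\ref{main}.

The proof uses no expansion. We diagonalize the field and show that only the
edge of the spectrum of its square contributes to the limit. We start from two
known structures: the Pfaffian formula of Borot and Wulkenhaar \cite{BW}, and
the rational function which solves the planar model for finite matrices
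\cite{GHW1,SW}. The reality of the field causes two difficulties which are
absent from the determinantal complex model of \cite{LSZ}. First, one has to
invert a compression of the Hilbert transform, with no spectral gap to rely on.
We do this by a positive commutator in the spirit of Mourre \cite{Mourre}, and
the commutator has the right sign because $\lambda>0$. Second, the sum over
eigenvalues which represents the field converges only through cancellations
between their signs. We control these by an inequality which holds for every
position of the eigenvalues.

Section~\ref{Sec:model} contains the facts which hold at any fixed cut-off. In
Section~\ref{Sec:mass} we choose the bare mass and locate the model in phase
space. The Pfaffian form is inverted in Section~\ref{Sec:inv}.
Section~\ref{Sec:edge} treats the edge of the spectrum, and
Section~\ref{Sec:limit} the field itself.

\section{The cut-off model as a Pfaffian ensemble}\label{Sec:model}

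\subsection{Matrix formulation}

In the matrix basis of Moyal space \cite{GW05,GW14} the $\star$-product is the
matrix product, and tempered distributions are the matrices of polynomial
growth. Put $\Psi=(Z\theta/4)^{1/2}(\Phi_{ab})$ and $m_0^2=-4\lambda L/\theta$.
With the cut-off, (\ref{action}) defines the probability measure
\begin{equation}\label{measure}
d\Prob\propto\exp\Big(-\Tr\big(EM+\tfrac\lambda4M^2\big)\Big)d\Psi\;,\qquad M:=\Psi^2-L\;,
\end{equation}
on Hermitian matrices of size $N=\Lambda(\Lambda+1)/2$. Here
$E=\diag(e_1\le\dots\le e_N)$ has the eigenvalue $n$ with multiplicity $n$, for
$n=1,\dots,\Lambda$.

Throughout, $0<\lambda<1/\pi$, $\beta:=(1-\alpha)/2$, $0<\eps<\alpha/10$, and
$\Lambda$ is large. The constants $c,C$ and those implied by $\lesssim$ and
$\asymp$ may depend on $\lambda,\mu,\eps$ and on fixed test functions. They
never depend on $\Lambda$ or on the scale $T$ used below. We write
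$\la x\ra=(1+|x|^2)^{1/2}$ and $\la f,g\ra=\int fg$, and $K^T$ is the transpose
for this bilinear pairing. The norm of $L^k(\Prob)$ is $\|\cdot\|_k$.

Let $x_1>\dots>x_N>-L$ be the eigenvalues of $M$, let $\xi_i=x_i+L$, and write
\begin{equation}\label{spectral}
\Psi_{ab}=\sum_i\sigma_i\sqrt{\xi_i}\,U_{ai}\overline{U_{bi}}\;,\qquad\sigma_i=\pm1\;.
\end{equation}
Given $x$, the unitary $U$ is independent of $\sigma$ and has a law
proportional to $\exp(-\Tr EU\diag(x)U^*)\,dU$. Define
\[
\gamma_u(x):=e^{-ux-\lambda x^2/4},\quad A:=-\partial-\tfrac\lambda2x,\quad
V:=\mathrm{span}\{x^j\gamma_n:0\le j<n\le\Lambda\}.
\]
Then $A\gamma_u=u\gamma_u$, $[A,A^T]=\lambda$ and $AV\subset V$. As in
\cite{BW}, the Harish-Chandra--Itzykson--Zuber formula and Schur's identity
$\prod_{i<j}\frac{s_i-s_j}{s_i+s_j}=\Pf[\frac{s_i-s_j}{s_i+s_j}]$ show that
$(x,\sigma)$ has a density proportional to
\begin{equation}\label{density}
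\Pf[\mathfrak a_{ij}-\sigma_i\sigma_j\mathfrak b_{ij}]\,\det[\varphi_a(x_i)]\prod_i\xi_i^{-1/2},\qquad
\mathfrak a_{ij}=\frac{\xi_i+\xi_j}{\xi_i-\xi_j}\,,\quad
\mathfrak b_{ij}=\frac{2\sqrt{\xi_i\xi_j}}{\xi_i-\xi_j}\,.
\end{equation}
Here $(\varphi_a)$ is a basis of $V$, the diagonal entries of
$\mathfrak a,\mathfrak b$ are zero, and a Pfaffian of odd size is bordered by
a column of ones.

\subsection{The signs}

Given $x$, the signs form a Coulomb gas of the kind met in the inhomogeneous
Haldane--Shastry chain \cite{CS}. We estimate it with a variant of the
classical identity between a squared Pfaffian and a Hafnian (see \cite{AS}).

\begin{Lemma}\label{signs}
With the sum running over all partial matchings of $\{1,\dots,N\}$,
\begin{equation}\label{matching}
(\Pf\mathfrak a)^2=\sum_{\mathfrak m}\prod_{\{i,j\}\in\mathfrak m}\mathfrak b_{ij}^2\;.
\end{equation}
For all $x$, all complex $c_i$ and $k\geq1$, with an absolute constant $C$,
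\[
\E\Big[\big|\textstyle\sum_i\sigma_ic_i\big|^k\,\Big|\,x\Big]^{1/k}\le C\,k^{1/4}\big(\sum_i|c_i|^{4/3}\big)^{3/4}.
\]
\end{Lemma}

\begin{proof}
The sum of $\prod_i(\xi_i-\xi_{\pi(i)})^{-1}$ over the cyclic permutations
$\pi$ of at least three indices vanishes. Indeed, inserting $l$ between $i$ and
$j$ produces the factor $(\xi_i-\xi_l)^{-1}-(\xi_j-\xi_l)^{-1}$, and these
factors telescope. Thus only fixed points and transpositions contribute to
$\det(t+\mathfrak b)$. For either parity of $N$ we have
$(\Pf\mathfrak a)^2=\det[1+\mathfrak a_{ij}]$, and this matrix is conjugate to
$\mathrm{Id}+\mathfrak b$ by $\diag(\sqrt{\xi_i})$. This proves
(\ref{matching}). Likewise $(\Pf\mathfrak b)^2$ is the sum over perfect
matchings.

Let $\sigma_I=\prod_{i\in I}\sigma_i$. Expanding (\ref{density}) gives
$\E[\sigma_I|x]=\pm\Pf\mathfrak b_I\Pf\mathfrak a_{I^c}/\Pf\mathfrak a$ for
even $|I|$, and zero otherwise. So $\E[\sigma_I|x]^2$ is the probability that
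$I$ is a union of pairs of a random matching with the weights
(\ref{matching}). For real $\tau_i$ and $s_i=|\tau_i|^{2/3}$, the
Cauchy--Schwarz inequality in $I$ yields
\[
\E\Big[\prod_i(1+\sigma_i\tau_i)\Big|x\Big]^2\le
\max_{\mathfrak m}\prod_{\{i,j\}\in\mathfrak m}(1+s_is_j)\cdot\prod_i(1+s_i^2)
\le\exp\Big(\frac32\sum_i|\tau_i|^{4/3}\Big).
\]
For real $c_i$ take $\tau_i=\tanh c_i$ and use $\log\cosh c\le|c|^{4/3}$. We
get $\E[\exp\sum\sigma_ic_i|x]\le\exp(2\sum|c_i|^{4/3})$. Hence, if
$\sum|c_i|^{4/3}=1$, the tail of $\sum\sigma_ic_i$ is at most $2e^{-ct^4}$,
and the moment bound follows.
\end{proof}

\subsection{The eigenvectors}

For a unitarily invariant Hermitian matrix with given simple spectrum, the
spectrum $\eta$ of a principal minor of corank one has the Vandermonde density
on the box given by interlacing \cite{Bar}. Now weight the matrix $G$ by
$\exp(-\sum_lc_lG_{ll})$ and delete row and column $i$. Integrating over the
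eigenvectors of the minor, we find for $\eta$ the law
\begin{equation}\label{minor}
d\Prob_d\propto\big|\det[e^{d_l\eta_j}]\big|\,d\eta\;,\qquad d_l=c_i-c_l\quad(l\ne i)\;,
\end{equation}
on the same box. It is symmetric in $d$ and extends continuously to coinciding
$d_l$.

\begin{Lemma}\label{monotone}
The law $\Prob_d$ is log-concave, satisfies the FKG inequality, and is
stochastically increasing in each $d_l$.
\end{Lemma}

\begin{proof}
These are standard consequences of total positivity, cf.\ \cite{KR}. Let
$\Delta>0$ be the determinant for increasingly ordered $d$ and $\eta$. Let
$\ell_j$ be the Lagrange basis of $\mathrm{span}(e^{d_l\,\cdot})$ at the nodes
$\eta$. For $j\ne j'$ we have
$\partial_j\partial_{j'}\log\Delta=-\ell_j'(\eta_{j'})\ell_{j'}'(\eta_j)$. This
is positive, because the only zeros of $\ell_j$ are simple zeros at the other
nodes, so that it has the signs of the Lagrange polynomial. The FKG inequality
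follows. Since $\sum_j\partial_j\log\Delta$ is constant, the Hessian has zero
row sums and is therefore negative semidefinite. Finally, by the
Desnanot--Jacobi identity $\Delta^2\partial_{d_l}\partial_{\eta_j}\log\Delta$
is a product of two non-negative determinants, in which $d_l,\eta_j$ are
respectively omitted and doubled. So raising $d_l$ multiplies the density by an
increasing function.
\end{proof}

\begin{Lemma}\label{deloc}
Let $m,k\ge1$ be integers and $w_i:=\sum_{a:\,e_a\le m}|U_{ai}|^2$. If
$x_j\geq x_i+k$, then $\E[w_i^k|x]\le k!\,(4m)^k\,\E[w_j|x]^k$.
\end{Lemma}

\begin{proof}
Let $n=m(m+1)/2<N$. By continuity we may perturb $E\ge1$ slightly to make its
spectrum simple. Apply (\ref{minor}) to $G=U^*EU$ and $c=x$. Then
\[
\sum_a\frac{|U_{ai}|^2}{e_a-u}=\rho(u)\prod_{a\le n}\frac{\eta_a-u}{e_a-u}\;,\qquad
\rho(u):=\frac{\prod_{n<a<N}(\eta_a-u)}{\prod_{a>n}(e_a-u)}\;.
\]
By interlacing, the product over $a\le n$ equals $1+\sum_{a\le n}s_a/(e_a-u)$
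with $s_a\geq0$ and $\sum s_a=\ell:=\sum_{a\le n}(\eta_a-e_a)$. Also $\rho$ is
a positive combination of the $(e_a-u)^{-1}$ with $a>n$. Thus
$w_i=\sum_{a\le n}s_a\rho(e_a)$ lies between $\ell\rho_0$ and $4m\,\ell\rho_0$,
where $\rho_0=\rho(0)$.

Both $\ell$ and $\rho_0$ increase in $\eta$, whereas $\rho_0e^{-\sum\eta_a}$
decreases. By Lemma~\ref{monotone}, the normalized measure $\rho_0^s\Prob_d$ is
log-concave and is dominated by $\Prob_{d+k}$ for $0\le s\le k$. Hence
$\E_d\rho_0^k\le(\E_{d+k}\rho_0)^k$. A non-negative log-concave variable
satisfies $\E\ell^k\le k!(\E\ell)^k$. Using this under $\rho_0^k\Prob_d$, and
then FKG, we get
\[
\E_d(\ell\rho_0)^k\le k!\,(\E_{d+k}\ell)^k(\E_{d+k}\rho_0)^k\le k!\,(\E_{d+k}\,\ell\rho_0)^k.
\]
Up to order, $d+k$ is componentwise at most the parameter vector of the index
$j$.
\end{proof}

\subsection{A generating function}

Fix distinct indices $a_1,\dots,a_k$. Let $x^l$ be the spectrum of the matrix
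$M^l$ obtained from $M$ by deleting the rows and columns $a_1,\dots,a_l$, so
that $x^0=x$. Put $D_l=e_{a_l}-A$. For smooth positive functions
$g_0,\dots,g_k$ which equal $1$ near $+\infty$, define $\Lo\varphi$ by
\begin{equation}\label{ode}
g_k^{-1}D_k\,g_{k-1}^{-1}\cdots g_1^{-1}D_1\,g_0^{-1}\Lo\varphi=D_k\cdots D_1\varphi\;,
\qquad\Lo\varphi=\varphi\text{ near }+\infty\;.
\end{equation}
Let $H$ be the Hilbert transform on $\R$. On $(-L,\infty)$ we use $\xi=x+L$,
the function $\nu=\xi^{-1/2}$ and an operator $J$. The principal value kernels
are
\[
H(x,x')=\frac1{\pi(x-x')}\;,\qquad J(x,x')=\frac{\xi+\xi'}{2\sqrt{\xi\xi'}}\,H(x,x')\;.
\]
If $N$ is odd, we adjoin a point $*$ to the half-line and its indicator
function to $V$. We set $J(x,*)=-J(*,x)=\nu(x)$, and $\Lo$ acts trivially at
$*$. We write $\det_V$ for the determinant of a bilinear form on $V$.

\begin{Lemma}\label{generating}
The form $J$ is non-degenerate on $V$, and for $s\in C_c^\infty(-L,\infty)$
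\begin{equation}\label{gen}
\E\Big[\prod_i\big(1+\sigma_is(x_i)\big)\prod_{l=0}^k\prod_ig_l(x_i^l)\Big]^2
=\frac{\det_V\big(\Lo^T(J-sHs)\Lo\big)}{\det_VJ}\;.
\end{equation}
\end{Lemma}

\begin{proof}
By continuity we may take the $e_a$ distinct and $\varphi_a=\gamma_{e_a}$. We
claim that
$\E[\prod_{l,i}g_l(x^l_i)|x]=\det[\Lo\varphi_a(x_i)]/\det[\varphi_a(x_i)]$.
Let $\gamma=\varphi_{a_1}$, so that $\gamma^{-1}D_1=\partial\gamma^{-1}$. By
(\ref{minor}), $y=x^1$ has a conditional density proportional to
$\det[(\varphi_a/\gamma)'(y_j)]_{a\neq a_1}$. For any functions $v_a$, the
integral of $\det[v_a'(y_j)]$ over the interlacing box is
$\pm\det[1,v_a(x_i)]$. The claim follows by induction on $k$.

Now sum (\ref{density}) over $\sigma$. This replaces
$(\mathfrak a_{ij}-\sigma_i\sigma_j\mathfrak b_{ij})/\sqrt{\xi_i\xi_j}$ by a
constant multiple of $(J-sHs)(x_i,x_j)$. De Bruijn's formula, which holds with
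principal values \cite[Lemma 2.1]{BW}, turns the integral over $x$ into the
Pfaffian of the form on $V$. In particular $\det_VJ$ is a non-zero multiple of
the squared partition function.
\end{proof}

\section{Mass renormalization}\label{Sec:mass}

\subsection{The spectral curve}

Up to normalization, the system (\ref{system}) below is the one found in
\cite{GHW1,SW}. We need solutions with bounds which are uniform in $\Lambda$.

\begin{Proposition}\label{curve}
There is an absolute constant $C_0$ with the following property. For
$\mu\geq C_0/(1-\pi\lambda)$ and every $\Lambda$ there are
$\kappa,\varrho_n>0$ and $0<t_1<\dots<t_\Lambda=1$ such that
\begin{equation}\label{system}
r(z):=\kappa z+\lambda\sum_{n=1}^\Lambda\frac{\varrho_nz}{z+t_n}\quad\text{satisfies}\quad
r(t_n)=n+\mu\;,\quad\varrho_nt_nr'(t_n)=n\;.
\end{equation}
Define $t_0>0$ by $r(t_0)=\mu$. Every solution satisfies $\kappa\asymp\Lambda$,
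$\varrho_n\asymp1$ and $zr'(z)\asymp r(z)\asymp(z/t_0)^{1-\alpha}$ on
$[t_0,1]$. If $z_0\to0$ and $z_0/t_0\to\infty$, then
$r(z_0z)/r(z_0)\to z^{1-\alpha}$ locally uniformly on $\C\setminus(-\infty,0]$.
\end{Proposition}

\begin{proof}
We first estimate an arbitrary solution. Let
\[
b(t):=tr'(t)=\kappa t+\lambda\sum_m\frac{\varrho_mt_mt}{(t+t_m)^2}\;,\qquad b_n:=b(t_n)=n/\varrho_n\;.
\]
Then $|d\log b/d\log t|\le1$. Since $dr=b\,dt/t$, the function $b$ is
$1$-Lipschitz in the variable $r$. If $b_n<n$, there are at least $b_n/2$
integers $m\in[n-b_n/2,n]$. They satisfy $m\geq n/2$, $b_m\le3b_n/2$ and
$\log(t_n/t_m)\le1$, and keeping only these terms gives $b_n\geq\lambda n/36$.
So $\lambda\varrho_n\le36$ in all cases.

For $z>0$ and $k(t)=z/(z+t)$ we claim, with an absolute constant, that
\[
\Big|\lambda\varrho_nk(t_n)-\lambda\int_{t_{n-1}}^{t_n}(r-\mu)\,k\,\frac{dt}t\Big|
\le C\int_{t_{n-1}}^{t_n}k\,\frac{dt}t\;.
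\]
If $b_n\geq2$, this holds because $k/b$ varies by a factor $1+O(1/b_n)$ on the
interval, which has length one in the variable $r$, and $\lambda n/b_n\le36$.
If $b_n<2$, then $\lambda n\le72$ and $\log(t_n/t_{n-1})\geq1/3$, and each term
on the left is bounded by the right side. Summing over $n$, we obtain
\begin{equation}\label{inteq}
r=\kappa z+\mathcal Kr-\mathcal K\min(r,\mu)+O\big(\sqrt{z/t_0}\big)\;,\qquad
\mathcal Kv(z):=\lambda\int_0^1\frac{z\,v(t)}{z+t}\frac{dt}t\;.
\end{equation}
Moreover $\min(r,\mu)\le2\mu\sqrt{z/t_0}$, because all $t_n$ exceed $t_0$.

Recall that $\int_0^\infty t^{s-1}k\,dt=\pi z^s/\sin\pi s$. Thus
$\mathcal K\sqrt z\le\pi\lambda\sqrt z$, and $G=(1-\mathcal K)^{-1}$ is a
positive operator of norm at most $(1-\pi\lambda)^{-1}$ on
$\sqrt z\,L^\infty(0,1)$. Since $\sin\pi\alpha=\pi\lambda$,
\[
(1-\mathcal K)z^{1-\alpha}=\lambda z\int_1^\infty\frac{t^{-\alpha}dt}{z+t}\in[z/\pi,z]\;,\qquad0<z\le1\;.
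\]
Hence $z^{1-\alpha}\le Gz\le\pi z^{1-\alpha}$. With $C'=C/(1-\pi\lambda)$,
equation (\ref{inteq}) now gives
\[
\kappa z^{1-\alpha}-C'\mu\sqrt{z/t_0}\le r(z)\le\pi\kappa z^{1-\alpha}+C'\sqrt{z/t_0}\;.
\]
If $\mu\geq2C'$, the choice $z=t_0$ shows $\kappa t_0^{1-\alpha}\asymp\mu$. As
$\alpha<1/2$ and $r$ increases, $r\asymp\mu(z/t_0)^{1-\alpha}$ on $[t_0,1]$.
Therefore $\kappa\asymp\Lambda$. Concavity and $r'\ge\kappa$ give
$zr'\asymp r$ for all $z\geq t_0$, and hence $\varrho_n\asymp1$.

For existence, rescale $z$ so that $\kappa=1$. Given
$(t,\varrho)\in(0,\infty)^{2\Lambda}$, form $r$ with a coupling
$\tau\in[0,\lambda]$, and put $t_n'=r^{-1}(n+\mu)$ and
$\varrho_n'=n/(t_n'r'(t_n'))$. This map is continuous, and constant for
$\tau=0$. The bounds above are uniform in $\tau$. Together with
$t_n\le b_n\le n+\mu$ they confine all fixed points to a compact set. The
Leray--Schauder theorem provides a fixed point for $\tau=\lambda$.

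Finally, by (\ref{inteq}) any limit $v$ of $r(z_0z)/r(z_0)$ satisfies
$v=\lambda\int_0^\infty vk\,dt/t$ and $v\asymp z^{1-\alpha}$. So
$v/z^{1-\alpha}$ is bounded and invariant under multiplicative convolution with
a positive probability density. It is constant by the Choquet--Deny theorem.
Vitali's theorem extends the convergence to the slit plane.
\end{proof}

From now on we fix such a $\mu$, choose a solution for each $\Lambda$, and set
\begin{equation}\label{L}
L:=2\sum_{n=1}^\Lambda\varrho_n-\frac{2\mu}\lambda\asymp\Lambda\;.
\end{equation}

\subsection{An obstacle function}

Let $R=r-\mu$. For $y\geq0$, $\Re R(iy)$ increases strictly from $-\mu$ to
$\lambda L/2$, and $\Im R(iy)\geq\kappa y$. By the argument principle, $R$ maps
the right half-plane conformally onto a domain $\Omega\subset\{\Re u>-\mu\}$
with analytic boundary. By Proposition~\ref{curve}, in the range
$1\ll|u|\ll\Lambda$ this domain is asymptotic to the sector
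$|\arg u|<\pi\beta$, with $C^1$ convergence of the rescaled boundary. Put
\[
q(u):=\frac{(\Re u)^2}\lambda\;,\qquad
\Xi:=\frac{R(z)+R(-z)}\lambda=-\frac{2\mu}\lambda-2\sum_n\frac{\varrho_nz^2}{t_n^2-z^2}\;.
\]
As a function of $u=R(z)\in\Omega$, $\Xi$ has a simple pole of residue $n$ at
each $n\le\Lambda$. On $\partial\Omega$ it equals $2\partial q/\partial u$.
Hence $B(u)=\exp(\mu^2/\lambda+\int_{-\mu}^u\Xi\,du)$ is holomorphic in
$\Omega$, with a zero of order $n$ at $n$. Define $\psi=\log|B|$ on $\Omega$
and $\psi=q$ elsewhere. This function is $C^1$ across $\partial\Omega$, so
\[
\Delta\psi=\frac2\lambda1_{\C\setminus\Omega}+2\pi\sum_nn\,\delta_n\;.
\]
Let $q_L=q$ for $\Re u\le\lambda L/2$, and $q_L=L\Re u-\lambda L^2/4$ otherwise.

\begin{Lemma}\label{obstacle}
We have $\psi\le q_L\le q$. In $\Omega$ we have $\psi<q$, and $\psi-q_L\to0$ at
infinity. Moreover:
\begin{enumerate}\itemsep0pt
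\item[(i)] $\Re u\geq c\min(|u|,\Lambda)-C$ on $\Omega$;
\item[(ii)] $q-\psi\gtrsim\dist(u,\partial\Omega)^2$ for $u\in\Omega$ with $C\le|u|\lesssim\Lambda$;
\item[(iii)] $q-\psi\geq c|u|^2-C$ in a fixed cone $|\Im u|\le c\Re u$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The behaviour at infinity follows from $\Xi=L+O(u^{-2})$ and from $\psi=q$ on
$\partial\Omega$. In the upper half of $\Omega$,
\begin{equation}\label{vertical}
\frac{\partial\psi}{\partial\Im u}=-\Im\Xi=2\sum_n\frac{\varrho_nt_n^2\,\Im z^2}{|t_n^2-z^2|^2}>0\;.
\end{equation}
Following a vertical ray to $\partial\Omega$ or to infinity gives
$\psi\le q_L$ and $\psi<q$.

For $\Re z\geq0$ we have $|r(z)|\asymp r(|z|)$ and
$|r'(z)|\lesssim r(|z|)/|z|$. Since $\Re\frac z{z+t_n}\geq\frac12$ for
$t_n\le|z|$, we get (i). In the range of (ii) there are at least $c\,r(|z|)$
indices with $t_n\asymp|z|$. So (\ref{vertical}) is at least
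\[
c\,r(|z|)\,\Re z\,\Im z/|z|^2\gtrsim\min\big(\dist(u,\partial\Omega),\Im u\big)\;.
\]
Integrating upwards over a length $\frac12\dist(u,\partial\Omega)$ gives (ii).
Koebe's theorem and $zr'\asymp r$ show that
$\dist(u,\partial\Omega)\gtrsim u$ for $u>0$. Thus (iii) follows from (ii) for
$|u|\le C\Lambda$, and from $\psi\le q_L$ for larger $|u|$.
\end{proof}

The next proof borrows the idea of the ordering theorem of de Branges
\cite{dB}.

\begin{Lemma}\label{psilimit}
There is a function $\psi_\infty$ such that $\psi-\psi_\infty\to0$ locally
uniformly as $\Lambda\to\infty$.
\end{Lemma}

\begin{proof}
We have $t_n/t_0\asymp n^{1/(1-\alpha)}$, $\varrho_n\asymp1$ and
$\kappa t_0\to0$. Along a subsequence, $R(t_0z)$ and $\Xi(t_0z)$ therefore
converge to series of the same form. Then $\psi$ converges to the function
built from these series in the same way. The limit domain is asymptotic to the
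sector $|\arg u|<\pi\beta$.

Let $\psi_1,\psi_2$ be two such limits, with domains $\Omega_1,\Omega_2$. The
set $\{\psi_1>\psi_2\}$ lies in $\Omega_2$, so $v_1=(\psi_1-\psi_2)_+$ is
subharmonic. We have $v_1\le q-\psi_2$, and the means of $\psi_2$ over discs
centred at $0$ are bounded below. Hence $v_1=O(|u|^2)$. The same holds for
$v_2=(\psi_2-\psi_1)_+$. Let $\vartheta_j(t)$ be the angular measure of
$\{v_j>0\}$ on the circle $|u|=t$. Then
$\vartheta_1+\vartheta_2\le2\pi\beta+o(1)$. If $v_j\not\equiv0$, Carleman's
estimate \cite[\S8.1]{Hayman} gives
\[
\log\max_{|u|=2\rho}v_j\geq\pi\int^\rho\frac{dt}{t\,\vartheta_j(t)}-C\;.
\]
If neither function vanishes, adding these bounds yields $4\geq2/\beta$, which
is false. So we may assume $\psi_1\geq\psi_2$, and then
$\Omega_1\subset\Omega_2$. The function $\psi_1-\psi_2$ is non-negative and
harmonic in $\Omega_1$. It vanishes with its gradient at the boundary point
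$-\mu$, and so it vanishes identically by Hopf's lemma. Thus $\psi_2=q$ on
$\partial\Omega_1$, which forces $\Omega_1=\Omega_2$ and $\psi_1=\psi_2$.
\end{proof}

\subsection{Localization in phase space}

The Bargmann transform $\B f(u)=\la f,\gamma_u\ra$ is a multiple of a unitary
map from $L^2(\R)$ onto the entire functions in $L^2(\C,e^{-2q})$. It turns
$A^T$ into multiplication by $u$. The coherent state
$\Gamma_u=\gamma_u/\|\gamma_u\|$ is centred at $x=-2\Re u/\lambda$, and
\begin{equation}\label{resolution}
f=\int_\C\Gamma_u\,\la\Gamma_{\bar u},f\ra\,\frac{d^2u}{\pi\lambda}\;.
\end{equation}
Let $Q^s$ be the Sobolev scale of the harmonic oscillator, with squared norm
$\int\la u\ra^{2s}|\la f,\Gamma_u\ra|^2d^2u$. We use the Hilbert spaces
\[
X:=H^{1/2}\cap L^2(\la x\ra^{1+2\eps}dx)\;,\qquad Y:=H^{1/2}\cap L^2(\la x\ra^{1-2\eps}dx)\;.
\]
They satisfy $Q^{1/2+\eps}\subset X\subset Y\subset Q^{1/2-\eps}$, and $H$ is
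bounded on $Y$. An element $\varphi\in V$ is regarded as a function on
$(-L,\infty)$. Estimates in terms of $\|\varphi\|_{X^*}$ hold for each of its
extensions to $\R$. Let
\[
S:=\{f\in L^2(-L,\infty):\la f,V\ra=0\}\;,\qquad
S_\infty:=\{f\in L^2(\R):\B f=O(e^{\psi_\infty})\}\;.
\]
We use H\"ormander's estimate \cite{Hor,Dem}, as is customary for weighted
Bergman kernels \cite{Berman}: if $\phi$ is subharmonic and
$\Delta\phi\geq\vartheta\geq0$, then $\bar\partial v=\eta$ has a solution with
$\int|v|^2e^{-2\phi}\le2\int|\eta|^2e^{-2\phi}/\vartheta$.

\begin{Lemma}\label{fock}
\begin{enumerate}\itemsep0pt
\item[(i)] For $f\in S$ we have $|\B f|\lesssim e^\psi\|f\|$. If $f\in X^*$ is
supported in $[-L,\infty)$ and annihilates $V$, then
$|\B f|\lesssim\la u\ra e^\psi\|f\|_{X^*}$.
\item[(ii)] For each $u$ there is $f_u\in S$ with
$\|\Gamma_u-f_u\|_X\lesssim\la u\ra e^{-c\dist(u,\Omega)^2}$. Consequently
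$|\la\varphi,\Gamma_u\ra|\lesssim\la u\ra e^{-c\dist(u,\Omega)^2}\|\varphi\|_{X^*}$
for $\varphi\in V$.
\item[(iii)] As $\Lambda\to\infty$, weak limits of elements of $S$ lie in
$S_\infty$, and every element of $S_\infty$ is a norm limit of elements of $S$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) The bounds are clear outside $\Omega$. By the support condition,
$|\B f|e^{-q_L}$ grows at most polynomially. So $\B f/B$ is holomorphic and of
polynomial growth in $\Omega$. Apply the Phragm\'en--Lindel\"of principle to
it, in the second case after division by $u+\mu+1$.

Conversely, every entire $F\in L^2(e^{-2\psi})$ lies in $\B S$. Indeed, it
vanishes to order $n$ at $n$, and the mean value inequality gives
$F=O(e^{q_L})$. The Paley--Wiener theorem then gives the support condition.

(ii) Let $d=\dist(u,\Omega)$. If $d\le1$, take $f_u=0$. Otherwise let $F$ be
$\B\Gamma_u$ times a smooth cut-off, equal to $1$ within distance $d/2$ of
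$\bar u$ and to $0$ beyond distance $d$. Let $\tau$ be the logarithmic
potential of a fixed smooth unit mass with compact support in $\{\Re u<-\mu\}$,
such that $\Delta\tau\le1/\lambda$. Solve $\bar\partial v=\bar\partial F$ with
$\phi=\psi-\tau$, and put $\B f_u=F-v$. Since $e^\tau\asymp\la\cdot\ra$ and
$|\B\Gamma_u|e^{-q}$ is a Gaussian centred at $\bar u$, the bound holds in
$Q^1\subset X$.

(iii) The first claim follows from (i) and Lemma~\ref{psilimit}. Let
$f\in S_\infty$, and let $\chi$ be smooth, equal to $1$ for $|u|\le1$ and to
$0$ for $|u|\geq2$. For $\rho'\gg\rho\gg1$ put
\[
F=\B f\cdot(1+u/\rho)^{-2}\,\big(1-\chi(4+4u/\rho)\big)\,\chi(u/\rho')\;.
\]
Choose a smooth bounded $\tau$ with $\Delta\tau\geq1$ on $1\le|u|\le2$ and
$\Delta\tau\geq0$ outside the disc $|u+4|\le1$. The potential of a suitable
measure of total mass zero will do. Solve $\bar\partial v=\bar\partial F$ with
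$\phi=\psi+\tau(u/\rho')$. Then $F-v\in\B S$. The two cut-offs contribute
\[
\limsup_{\Lambda\to\infty}\int|v|^2e^{-2q}\le C_f\big(\rho^{-2}+\rho^4/\rho'^2\big)\;.
\]
Let $\rho'\to\infty$ and then $\rho\to\infty$, so that $F\to\B f$ in
$L^2(e^{-2q})$.
\end{proof}

Let $\chi_\Lambda$ be a fixed smooth function of $x/L$ which vanishes for
$x\le-3L/4$ and equals $1$ for $x\geq-L/2$.

\begin{Lemma}\label{smooth}
Let $\chi\in C_c^\infty(\R)$. There are $\delta,C>0$ such that, with
\[
\Pi_T\varphi:=\chi(x/T)\int_{|u|\le CT}\Gamma_u\,\la\chi_\Lambda\Gamma_{\bar u},\varphi\ra\,\frac{d^2u}{\pi\lambda}\;,
\]
the following holds for every fixed $m$. For $\varphi\in V$,
$1\le T\le\delta\Lambda$ and $t\geq0$,
\[
\|\chi(x/T)\varphi-\Pi_T\varphi\|_{Q^m}\lesssim\|\varphi\|_{X^*}\;,\qquad
\|\chi(x-t)\varphi\|_{Q^m}\lesssim e^{-ct}\|\varphi\|_{X^*}\;.
\]
\end{Lemma}

\begin{proof}
Let $\|\varphi\|_{X^*}=1$. We begin with a crude bound. By \cite{BE}, a real
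sum $g$ of $N$ exponentials with real exponents satisfies
$|g'(y)|\le2N\sup_I|g|/\dist(y,\partial I)$ on any interval $I$. This passes to
confluent limits. Take $I$ of length one, and let $y_0$ maximize
$\dist(y,\partial I)^2|g(y)|$. Then $|g|\geq|g(y_0)|/2$ on an interval of
length $c\dist(y_0,\partial I)/N$. Testing against a bump function there bounds
the maximum by $CN^{3/2}\|g\|_{H^{-1}(I)}$. Near any point $y$, $\varphi$ is
$e^{-\lambda(x-y)^2/4}$ times such a sum. Hence, in every $Q^m$, the norms of
$\chi(x/T)\varphi$ and $\chi(x-t)\varphi$ are bounded by powers of $\Lambda$
and $\Lambda+t$ respectively.

Let $\varphi'$ be the part $|u|\le e^\Lambda$ of (\ref{resolution}). By
Lemma~\ref{obstacle}(i),
\[
(\Re u)^2+\dist(u,\Omega)^2\geq c\min(|u|,\Lambda)^2-C\;.
\]
Combine Lemma~\ref{fock}(ii) with the Gaussian decay of $\chi(x/T)\Gamma_u$ for
$|\Re u|\gg T$. For large $C$ and small $\delta$, a point $|u|\geq CT$ then
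contributes $O(\la u\ra^{m+1}e^{-c\min(|u|,\Lambda)^2})$ to
$\chi(x/T)\varphi'$ in $Q^m$. For $|u|\le CT$, inserting $\chi_\Lambda$ costs
$O(e^{-c\Lambda^2})$. So $\chi(x/T)\varphi'-\Pi_T\varphi$ is bounded in every
$Q^m$. The remainder $\chi(x/T)(\varphi-\varphi')$ is $O(e^{-\Lambda})$ in
$Q^{-2}$ and $O(\Lambda^C)$ in $Q^{m+1}$. By interpolation it is
$O(e^{-c\Lambda})$ in $Q^m$.

For the second bound, cut at $|u|\le e^{\Lambda+t}$. As
$\dist(u,\Omega)\geq-\mu-\Re u$, the main part gains a factor $e^{-ct^2}$, and
the remainder is $O(e^{-c(\Lambda+t)})$.
\end{proof}

\section{Inversion of the Pfaffian form}\label{Sec:inv}

\subsection{A positive commutator}

A \emph{datum} is a pair $d=(h,k)$ of real functions
$h\in C_c^\infty(-L,\infty)$ and $k\in\mathcal S(\R)$, with the norm of
$X\oplus X$. By Lemma~\ref{generating} there is a unique $\varphi\in V$ such
that
\begin{equation}\label{response}
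f:=h+J(k-\varphi)\quad\text{on }(-L,\infty)\qquad\text{annihilates }V\;.
\end{equation}
We extend $f$ by zero and call $(\varphi,f)$ the \emph{response} to $d$. For
$h=0$ we write $\varphi=Pk$. The form
\[
\omega(d',d):=\la h',\varphi\ra+\la k',f-h\ra=\la h'+Jk',\varphi\ra+\la k',Jk\ra
\]
is antisymmetric, since $\la h'+Jk',\varphi\ra=\la J\varphi',\varphi\ra$.

For even $N$ we call $d$ \emph{regular} if $\la\nu,k-\varphi\ra=0$. For odd $N$
this equation is part of (\ref{response}), but the coordinate of $\varphi$ at
$*$ adds a multiple of $\nu$ to $f$. We then call $d$ regular if this
coordinate vanishes. In both cases regularity is one linear condition.

\begin{Proposition}\label{mourre}
For regular data, $Hf+k-Hh$ is an extension of $\varphi$, and with this
extension $\|f\|_Y+\|\varphi\|_Y\lesssim\|d\|$. For arbitrary data,
$|\omega(d',d)|\lesssim\|d'\|\,\|d\|$.
\end{Proposition}

\begin{proof}
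Let $d$ be regular and $v(s)=(k-\varphi)(s^2-L)$. This is an even Schwartz
function with integral zero. The kernel of $J$ differs from
$(\xi/\xi')^{1/2}H$ by a multiple of $\nu\otimes\nu$. The substitution
$\xi=s^2$ therefore gives $(f-h)(x)=(Hv)(\sqrt\xi)$. Thus $f$ is
$O(\xi^{1/2})$ at $-L$ and $O(\xi^{-3/2})$ at infinity, with the corresponding
bounds for $f'$. The function $v+iHv$ extends analytically to the upper
half-plane and is real on the imaginary axis. Composing it with $\sqrt\xi$
shows that $H(f-h)=\varphi-k$ on $(-L,\infty)$.

These bounds justify the identities
$\la f',Hf\ra=-\||\partial|^{1/2}f\|^2$ and
$\la xf,Hf\ra=\frac1{2\pi}(\int f)^2$. So
\begin{equation}\label{positive}
-\la A^Tf,Hf\ra=\||\partial|^{1/2}f\|^2+\frac\lambda{4\pi}\Big(\int f\Big)^2 .
\end{equation}
Since $AV\subset V$ and $f(-L)=0$, we have $\la A^Tf,\varphi\ra=0$. Hence the
left side equals $\la A^Tf,k-Hh\ra$. We use
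$\la xf,Hh\ra=-\la Hf,xh\ra+\frac1\pi\int f\int h$ and absorb $\int f$. This
gives
\begin{equation}\label{energy}
\||\partial|^{1/2}f\|^2\lesssim\|f\|_Y\|d\|+\|d\|^2 .
\end{equation}

Next let $s=\frac12-\eps$. The marginals of $|\la f,\Gamma_u\ra|^2$ are
Gaussian averages of $|f|^2$ and $|\hat f|^2$. By Lemmas~\ref{obstacle}(iii)
and \ref{fock}, $\la f,\Gamma_u\ra$ has Gaussian decay in a cone around the
positive axis, and $\la\varphi,\Gamma_u\ra$ in a cone around the negative
axis. Outside these cones $|\Re u|\lesssim|\Im u|$. Hence
\[
\|x_-^sf\|\lesssim\|f\|_{H^{1/2}}\;,\qquad\|x_+^s\varphi\|\lesssim\|\varphi\|_{H^{1/2}}\;.
\]
The compression $H_+$ of $H$ to $(0,\infty)$ is a Mellin multiplier:
\begin{equation}\label{mellin}
H_+x^{-a}=-\cot(\pi a)\,x^{-a}\;.
\end{equation}
It is invertible on $L^2(x^{2s}dx)$, which corresponds to $\Re a=\frac12+s$.
Also $H$ is bounded on $L^2(|x|^{2s}dx)$. So
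$\||x|^sf\|\lesssim\|x_-^sf\|+\|x_+^sHf\|$, and we get
$\|f\|_Y\lesssim\|f\|_{H^{1/2}}+\|d\|$. The embedding $Y\subset L^2$ is compact
and $|\partial|^{1/2}$ is injective. Therefore
$\|f\|\le\delta\|f\|_Y+C_\delta\||\partial|^{1/2}f\|$ for any $\delta>0$. It
follows that $\|f\|_Y\lesssim\||\partial|^{1/2}f\|+\|d\|$, and (\ref{energy})
gives the first claim.

Every plane of data has an orthonormal basis with one regular member. An
antisymmetric form on a plane is determined by its value on a basis. This
proves the second claim.
\end{proof}

By duality the response is bounded with values in $X^*\oplus X^*$. It is thus
the sum of a bounded map into $Y\oplus Y$ and a bounded map of rank at most one
into $X^*\oplus X^*$. We extend it by continuity and complex linearity.

\subsection{Removal of the cut-off}

\begin{Lemma}\label{unique}
If $f\in S_\infty\cap Y$ and $Hf$ annihilates $S_\infty$, then $f=0$.
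\end{Lemma}

\begin{proof}
We may take $f$ real. By Lemma~\ref{fock}(ii) and (iii), for $\rho>0$ there is
a real $g_\rho\in S_\infty$ with
$\|g_\rho-\Gamma_{-\rho}\|\lesssim e^{-c\rho^2}$. Consider the Gaussian
convolution $v(x)=\la f,\Gamma_{-\lambda x/2}\ra\in Y$. It has Gaussian decay
as $x\to-\infty$ by Lemma~\ref{obstacle}(iii). Pairing $Hf$ with $g_\rho$
shows that $Hv$ has Gaussian decay as $x\to+\infty$.

Let $v_+$ be $v1_{x>0}$ plus a bump function in $(0,1)$ with integral
$\int_{x<0}v$. Then $H_+v_+=O(x^{-2})$ at infinity. The inverse of the symbol
(\ref{mellin}) is holomorphic and bounded on closed substrips of
$\frac12<\Re a<\frac32$. Shifting the Mellin contour gives
$x^{3/4}v_+\in L^2$. So there is a sequence $\rho\to\infty$ along which
\[
c_\rho:=\la f,\Gamma_{-\rho}\ra/\la g_\rho,\Gamma_{-\rho}\ra=O(\rho^{-5/4})\;.
\]
The function $\B(f-c_\rho g_\rho)$ vanishes at $-\rho$. Dividing it by
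$u+\rho$ yields a real $\eta\in S_\infty\cap Q^1$ with
$(A^T+\rho)\eta=f-c_\rho g_\rho$. From $[A,A^T]=\lambda$ we get
$\|\eta\|=O(1)$. The equation then shows $\eta\to0$ in $Q^{-1}$, and hence
$\rho\eta\to f$ in $\mathcal S'$.

The identity (\ref{positive}) holds on $Q^1$, and
$\la f,H\eta\ra=0=\la\eta,H\eta\ra$. Therefore
\[
\||\partial|^{1/2}\eta\|^2\le|c_\rho\la g_\rho,H\eta\ra|
=O(\rho^{-5/4})\big(\sqrt{\log\rho}\;\||\partial|^{1/2}\eta\|+\rho^{-2}\big)\;,
\]
where the frequencies below $\rho^{-4}$ were estimated by $\|\eta\|$. So
$\rho\||\partial|^{1/2}\eta\|\to0$. Thus $\hat f$ is supported at the origin,
and $f=0$.
\end{proof}

\begin{Proposition}\label{omegalimit}
For $d,d'\in\mathcal D:=C_c^\infty(\R)\oplus\mathcal S(\R)$, the numbers
$\omega(d',d)$ converge as $\Lambda\to\infty$.
\end{Proposition}

\begin{proof}
Let $\mathcal D_\infty$ be the space of $(h,k)\in\mathcal D$ for which there is
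$f\in S_\infty\cap Y$ such that $\varphi=Hf+k-Hh$ annihilates $S_\infty$. By
Lemma~\ref{unique}, $f$ is unique. So
$\omega_\infty(d',d)=\la h',\varphi\ra+\la k',f-h\ra$ is well defined on
$\mathcal D\times\mathcal D_\infty$. For $d'\in\mathcal D_\infty$ it equals
$\la f',Hf\ra-\la h',Hh\ra+\la h',k\ra-\la k',h\ra$, which is antisymmetric.

Take a subsequence along which $\omega$ converges pointwise. We may assume that
the unit normals to the regular data converge weakly in $X\oplus X$, using zero
if the regular data are dense. Let $\mathcal D_0$ be the subspace of
$\mathcal D$ orthogonal to the limit. It has codimension at most one. Each
$d\in\mathcal D_0$ is a norm limit of regular data. Their responses are bounded
in $Y$, and hence precompact in $L^2$. By Lemma~\ref{fock}(iii),
$d\in\mathcal D_\infty$ and $\omega(\cdot,d)\to\omega_\infty(\cdot,d)$.

In particular $\mathcal D_\infty$ has codimension at most one, so
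$\omega_\infty$ has a unique antisymmetric extension to
$\mathcal D\times\mathcal D$. The limit of $\omega$ is antisymmetric and agrees
with this extension on $\mathcal D\times\mathcal D_0$, hence everywhere. It is
therefore independent of the subsequence.
\end{proof}

\subsection{Determinants}

We now bound the right side of (\ref{gen}), which we denote by $\mathcal Z$.
Write $\Lo=1+K$ and $W=-\Lo^TsHs\Lo$. Only the restrictions of $K$ to $V$ and
of $W$ to $V\times V$ matter, so we may extend them as we like. We only use
operators for which $K\varphi$ on $(-L,\infty)$ is determined by $\varphi$ on
$(-L,\infty)$. Denote the Schatten norms by $\mathfrak S_p$, and put
\[
\tn K:=\|K\|_{\mathfrak S_2(Y,X)}+\|K^T\|_{\mathfrak S_2(Y,X)}+\|K\|_{X^*\to X}\;.
\]
The embedding $Q^4\subset X$ is of trace class. So a map $V\to Q^4$ which is
bounded for the norm of $X^*$ has an extension bounded in
$\mathfrak S_1(X^*,X)$. The decomposition of the response gives
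\begin{equation}\label{trace}
|\Tr PK|\lesssim\|K\|_{\mathfrak S_1(Y,X)}+\|K\|_{X^*\to X}\;.
\end{equation}
The following reduction is of the kind used by Tracy and Widom \cite{TW}.

\begin{Lemma}\label{det}
On the completed space of data, with $k$ taken modulo functions supported in
$x\le-L$, define $\mathcal T(h,k)=(K^T(h-f)+W\varphi,\;K\varphi)$. If $K$ and
$W$ belong to $\mathfrak S_1(X^*,X)$, then $\mathcal Z=\det(1+\mathcal T)$ and
$\|\mathcal T\|_{\mathfrak S_1}\lesssim\|K\|_{\mathfrak S_1}+\|W\|_{\mathfrak S_1}$.
If $W=0$, then
\begin{equation}\label{detbound}
\mathcal Z\le\exp\big(2\Tr PK+C\tn K^2\big)\;.
\end{equation}
\end{Lemma}

\begin{proof}
First let $K$ and $W$ have finite rank and smooth compactly supported kernels.
Put $\iota\varphi=((K^TJ(1+K)+W)\varphi,K\varphi)$ and $\pi(h,k)=\varphi$. By
(\ref{response}), $\mathcal Z=\det(1+\pi\iota)=\det(1+\iota\pi)$. Multiplying
$1+\iota\pi$ on the left by the unipotent map $(h,k)\mapsto(h-K^TJk,k)$ gives
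$1+\mathcal T$. For $W=0$, both diagonal blocks of $\mathcal T$ have trace
$\Tr PK$, by the antisymmetry of $\omega$. So
$\mathcal Z=\det_2(1+\mathcal T)\,e^{2\Tr PK}$.

At fixed $\Lambda$ both identities pass to general $K$ and $W$ by mollification
and truncation. The decomposition of the response gives the bound in
$\mathfrak S_1$, and $\|\mathcal T\|_{\mathfrak S_2}\lesssim\tn K$ for $W=0$.
It remains to use
$|\det_2(1+\mathcal T)|\le\exp(\frac12\|\mathcal T\|_{\mathfrak S_2}^2)$, see
\cite{Simon}.
\end{proof}

\begin{Lemma}\label{volterra}
Let $K$ have the kernel $1_{x<t}\,e^{-\lambda(x^2-t^2)/4}\,\mathsf k(x,t)$.
Suppose that $\mathsf k$ vanishes for $t\geq0$, and that $\mathsf k$ and its
first derivatives are $O(\la t\ra^{-\eta}e^{C|x-t|})$. If $\eta\geq0$, then $K$
and $K^T$ are bounded $L^2\to Q^1$ and $Q^{-1/2}\to Q^{1/2}$. If $\eta>0$, they
are also Hilbert--Schmidt on $Q^{1/2}$.
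\end{Lemma}

\begin{proof}
The kernel is $O(\la t\ra^{-\eta}e^{-c\la t\ra|x-t|-c|x-t|^2})$. Multiplication
by $x$ or $t$, or one derivative, costs a factor $\la t\ra$. A derivative also
adds a bounded multiplication operator from the jump. Schur's test gives
boundedness $L^2\to Q^1$. Duality and interpolation give the second bound. If
$\eta>0$, the kernel is square integrable. So are the kernels of
$\la x\ra^{\pm1}K\la x\ra^{\mp1}$ and of $[\partial,K]$, the latter being
obtained by applying $\partial_x+\partial_t$. Hence $K$ and $K^T$ are
Hilbert--Schmidt on $L^2$ and on $Q^1$, and we interpolate.
\end{proof}

Multiplication by $\la x\ra^{-\eps}$ maps $Y\to Q^{1/2}$ and $Q^{1/2}\to X$. So
$\tn K\lesssim1$ whenever $\eta>2\eps$. We write $K_b$ for the operator with
$\mathsf k(x,t)=b(t)$. It satisfies $AK_b=b$.

\section{The edge of the spectrum}\label{Sec:edge}

\subsection{Means and fluctuations}

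\begin{Lemma}\label{means}
Let $\chi\in C_c^\infty(\R)$, and let $T\to\infty$ with $T/\Lambda\to0$. Then
\[
T^{-2}\Tr P\chi(x/T)\to\frac{\lambda\tan\pi\beta}{2\pi}\int\chi(x)\,x_-\,dx\;.
\]
If $\chi$ is supported in $(-\infty,0)$ and $b=T^{-1}\chi(x/T)$, then
$\Tr PK_b\to\beta\int\chi$.
\end{Lemma}

\begin{proof}
Let $K$ be $\chi(x/T)$ or $T^2K_b$. Let $\mathfrak s(u)$ be
$\chi(-2\Re u/\lambda T)$ in the first case, and $T/u$ times this function in
the second. For $|u|\le CT$ we have
\begin{equation}\label{symbol}
\|K\Gamma_u-\mathfrak s(u)\Gamma_u\|_X\lesssim T^{-1/2+\eps}\;.
\end{equation}
For $K_b$ this follows from $uK_b\Gamma_u=b\Gamma_u+K_{b'}\Gamma_u$ and
Lemma~\ref{volterra} if $|u|\geq cT$; for smaller $|u|$ both terms are
exponentially small. Form $\Pi_T$ with a cut-off equal to $1$ on the support of
$\chi$. By Lemma~\ref{smooth}, $\Tr PK=\Tr PK\Pi_T+O(T)$.

Consider the map $\varphi\mapsto\la\chi_\Lambda\Gamma_{\bar u},\varphi\ra$ into
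$L^2(|u|\le CT)$. Its norm on $X^*$ and its Hilbert--Schmidt norm on $Y$ are
both $O(T^{1/2+\eps})$. This implies
\begin{equation}\label{Pinorm}
\tn{\Pi_T}\lesssim T^{1+2\eps}\;.
\end{equation}
By (\ref{trace}) it also implies that an operator
$\int_{|u|\le CT}k_u\la\chi_\Lambda\Gamma_{\bar u},\cdot\ra\,d^2u$ contributes
at most $CT^{1/2+\eps}(\int\|k_u\|_X^2\,d^2u)^{1/2}$ to the trace. So the error
(\ref{symbol}) contributes $O(T^{1+2\eps})$. The set where $|u|\le T^{3/4}$ or
$\dist(u,\partial\Omega)\le T^{1/2}$ has area $O(T^{3/2})$ and contributes
$O(T^{7/4+2\eps})$.

For the remaining $u$ we need $\la h,P\Gamma_u\ra$ with
$h=\chi_\Lambda\Gamma_{\bar u}$. Outside $\Omega$ it is $O(e^{-cT})$ by
Lemma~\ref{fock}(ii). By antisymmetry it equals
$\la h,\Gamma_u\ra-\la f,\Gamma_u\ra$, where $f$ belongs to the response to
$(h,0)$. Inside $\Omega$ this is $1+O(e^{-cT})$ by Lemmas~\ref{fock}(i) and
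\ref{obstacle}(ii). Thus
$\Tr PK=\int_\Omega\mathfrak s\,d^2u/(\pi\lambda)+o(T^2)$. Replacing $\Omega$
by the sector $|\arg u|<\pi\beta$ gives both limits.
\end{proof}

Let $\mathcal N(T)$ be the number of $x_i>-T$.

\begin{Proposition}\label{counting}
The expected number of $x_i$ in a fixed compact set is bounded, and
$\Prob(x_1>T)\lesssim e^{-cT}$. For $C\le T\le L$, the event
\[
\mathcal E_T:=\{\mathcal N(T/2)\geq cT^2,\ \mathcal N(2T)\le CT^2\}
\quad\text{satisfies}\quad\Prob(\mathcal E_T^c)\lesssim\exp(-cT^{1-2\eps})\;.
\]
\end{Proposition}

\begin{proof}
Differentiating (\ref{gen}) gives $\E\sum_i\chi(x_i)=\Tr P\chi$. So the first
two claims follow from Lemma~\ref{smooth} and (\ref{trace}). Let
$0\le\chi\le1$ and $\tau=T^{-1-2\eps}$. By Lemma~\ref{smooth}, (\ref{Pinorm})
and (\ref{detbound}),
\[
\E\prod_i\big(1\pm\tau\chi(x_i/T)\big)\lesssim\exp\big(\pm\tau\Tr P\chi(x/T)\big)\;.
\]
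If $\int\chi\,x_->0$, the trace is of order $T^2$ for $C\le T\le\delta\Lambda$,
by Lemma~\ref{means}. Markov's inequality and the bound on $x_1$ prove the last
claim in this range. For larger $T$, use the monotonicity of $\mathcal N$ and
$N\le\Lambda^2$.
\end{proof}

Let $\zeta_l$ be the indicator function of
$(x^l_1,\infty)\cup\bigcup_j(x^l_{j+1},x^{l+1}_j)$. By Cramer's rule, the
diagonal entry of $(z-M^l)^{-1}$ with index $a_{l+1}$ is
\begin{equation}\label{weyl}
m_l(z)=\frac{\prod_j(z-x_j^{l+1})}{\prod_j(z-x_j^l)}
=\frac1{z-x_1^l}\exp\Big(-\int_{-\infty}^{x_1^l}\frac{\zeta_l(t)\,dt}{z-t}\Big).
\end{equation}

\begin{Proposition}\label{concentration}
Fix $a_1,\dots,a_{l+1}$. Let $b$ be supported in $(-\infty,-1]$, with
$|b^{(j)}(t)|\lesssim\la t\ra^{-3\eps}$ for each $j\ge0$. Then
$\E\exp|\int b\,\zeta_l-\Tr PK_b|\lesssim1$.
\end{Proposition}

\begin{proof}
Take $k=l+1$ and $g_l=g_{l+1}^{-1}=\exp\int_x^\infty b$, with all other $g$
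equal to $1$. The product in (\ref{gen}) is $\exp\int b\,\zeta_l$, and
(\ref{ode}) reads
\[
(D_{l+1}+b)D_l\cdots D_1K\varphi=-b\,D_l\cdots D_1\varphi\;.
\]
Conjugation by $\gamma_0$ turns $D_j$ into $\partial+e_{a_j}$. After this
conjugation, the Green function of the left side is $-1_{x<t}\,G(x,t)$. Here
$G=(x-t)^l/l!+O(|x-t|^{l+1})$ near the diagonal, and all derivatives of $G$ are
$O(e^{C|x-t|})$. We integrate by parts $l$ times, without boundary terms. Then
$K$ takes the form of Lemma~\ref{volterra} with $\eta=3\eps$, the same bounds
on second derivatives, and $\mathsf k(t,t)=b(t)$. In particular
$\tn K\lesssim1$.

The kernel of $K-K_b$ has no jump, so $A(K-K_b)$ is again of this form. Let
$\rho$ be smooth, supported in $t\le0$, and equal to $\la t\ra^{-3\eps/2}$ for
$t\le-1$. In
\[
\la x\ra^\eps(K-K_b)\la x\ra^\eps=\big(\la x\ra^\eps K_\rho\big)\big(\rho^{-1}A(K-K_b)\la x\ra^\eps\big)
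\]
both factors are Hilbert--Schmidt on $Q^{1/2}$. So $\Tr P(K-K_b)=O(1)$ by
(\ref{trace}). Now apply (\ref{detbound}) to $b$ and to $-b$.
\end{proof}

Note that the centring $\Tr PK_b$ does not depend on the deleted rows. Let
$\chi_-$ be smooth and decreasing, equal to $1$ on $(-\infty,-2]$ and to $0$ on
$[-1,\infty)$. With $a_1=1$ define
\[
b_T(t):=\frac{\chi_-(t/T)}{|t|}\;,\qquad c_\Lambda:=\exp\Big(-\E\int b_1\zeta_0\Big).
\]
Proposition~\ref{concentration} applies to $T^{1-3\eps}b_T$. With
Lemma~\ref{means} it shows that $\E\int(b_T-b_{2T})\zeta_0\to\beta\log2$ for
$1\ll T\ll\Lambda$. This quantity always lies in $[0,\log2]$, and it vanishes
for $T\geq L$. Summing over dyadic scales, we obtain
\begin{equation}\label{cLambda}
c_\Lambda=\Lambda^{-\beta+o(1)}\;,\qquad
\Big\|\exp\Big(-\int b_T\zeta_0\Big)\Big\|_k\lesssim c_\Lambda T^{\beta+\eps}
\quad\text{for }1\le k\lesssim T^{1-3\eps}.
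\end{equation}

\subsection{Convergence of the eigenvalues}

\begin{Proposition}\label{eigenvalues}
The variables $\sigma_i$ and $x_i^l$, for $i\geq1$ and $0\le l\le k$, converge
jointly in the sense of finite-dimensional distributions. In the limit the
interlacing is almost surely strict.
\end{Proposition}

\begin{proof}
Let $s$ and all $g_l-1$ have compact support, with $|s|<1$. Then $K\varphi$ and
$s\Lo\varphi$ depend only on $\chi\varphi$ for some fixed $\chi\in C_c^\infty$,
continuously in the Schwartz topology. By Lemma~\ref{smooth}, $\chi\varphi$ is
bounded in every $Q^m$. Truncating its Hermite expansion approximates $K$ and
$W$ on $V$ in $\mathfrak S_1(X^*,X)$, uniformly in $\Lambda$, by operators of
finite rank which do not depend on $\Lambda$. For these,
$\det(1+\mathcal T)$ is a polynomial in finitely many values of $\omega$. By
Lemma~\ref{det} and Proposition~\ref{omegalimit}, the positive expectation in
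(\ref{gen}) converges. These expectations determine the joint law of the point
processes and the signs. Proposition~\ref{counting} and interlacing give
tightness, also for the labelled points.

Next let $0\le\chi\le1$ be a bump function of width $O(\delta)$ in a fixed
compact interval $I$. Take $g_0=1$ and $g_l=1+\delta^{-3/4}\chi$ for $l\geq1$.
These functions are bounded in $L^{4/3}(I)$. Integrating (\ref{ode}) step by
step shows that $K\varphi$ is locally bounded in $W^{1,4/3}\subset H^{1/2}$,
with a Gaussian tail. So $K:C^k(I)\to X$ is bounded uniformly in $\delta$. By
Lemmas~\ref{smooth} and \ref{det}, the expectation in (\ref{gen}) is bounded.
Hence the probability that the levels $1,\dots,k$ together have two points in a
given interval of length $\delta$ is $O(\delta^{3/2})$. In the limit all these
points are distinct.

It remains to treat level $0$. Given $y=x^1$, the density of $x$ is
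proportional to $\Pf\mathfrak a\prod_i\xi_i^{-1/2}\gamma_{e_{a_1}}(x_i)$ on the
interlacing box. Suppose that $y_i\in I$ is at distance at least $2\rho$ from
its neighbours, with $\rho\le1$. Fix all $x_j$ with $j\neq i,i+1$. By
(\ref{matching}), the density of $(x_i,x_{i+1})$ on
$[y_i,y_i+\rho]\times[y_i-\rho,y_i]$ is comparable to $c_1/(x_i-x_{i+1})+c_2$
for some $c_1,c_2\geq0$. So $x_i-x_{i+1}<\delta$ has conditional probability
$O(\delta/\rho)$, and the $x_i$ are distinct in the limit. If moreover
$x_{i+1}\le y_i-\rho$ is fixed, the density of $x_i$ on $[y_i,y_i+\rho]$ is
comparable to a constant. This excludes $x_i=y_i$ in the limit, and
$x_{i+1}=y_i$ is excluded in the same way.
\end{proof}

\subsection{Convergence of the eigenvectors}

\begin{Proposition}\label{eigenvectors}
The variables $U_{ai}\overline{U_{bi}}/c_\Lambda$ converge jointly with those
of Proposition~\ref{eigenvalues}, taken with $a_l=l$. The limits of
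$|U_{1i}|^2/c_\Lambda$ are almost surely positive.
\end{Proposition}

\begin{proof}
In this proof $o(1)$ denotes a variable which tends to zero in probability as
$T\to\infty$, uniformly for large $\Lambda$. By
Proposition~\ref{concentration}, $\int b_T\zeta_l-\E\int b_T\zeta_0=o(1)$. So,
by (\ref{weyl}) and locally uniformly in $z$,
\[
\frac{m_l(z)}{c_\Lambda}=\frac{e^{o(1)}}{z-x_1^l}\exp\Big(\E\int(b_1-b_T)\zeta_0
-\int_{-\infty}^{x_1^l}\frac{1-\chi_-(t/T)}{z-t}\,\zeta_l(t)\,dt\Big).
\]
The last exponential involves only the points above $-2T$ and a convergent
constant. Let $p_i^l$ be the residue of $m_l$ at $x_i^l$, and let $q_j^l$ be
the residue of $-1/m_l$ at $x_j^{l+1}$. It follows that $p^l_i/c_\Lambda$ and
$c_\Lambda q^l_j$ converge jointly with the points and signs. Their limits are
positive, by strict interlacing.

Let $U^l$ diagonalize $M^l$, and write $y=x^{l+1}$. In the eigenbasis of
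$M^{l+1}$, the first column of $M^l$ has the components
$(q^l_j)^{1/2}e^{i\vartheta_j}$. By unitary invariance the phases are uniform,
and independent of each other, of all spectra and signs, and of $U^{l+1}$. For
$a>l+1$ put
\[
v_a(z):=\sum_j\frac{(q_j^l)^{1/2}e^{i\vartheta_j}\,U^{l+1}_{aj}}{z-y_j}\;.
\]
With a suitable choice of phases, the eigenvalue equation gives
\begin{equation}\label{recursion}
U^l_{l+1,i}=(p_i^l)^{1/2}\;,\qquad U^l_{ai}=(p_i^l)^{1/2}\,v_a(x_i^l)\;.
\end{equation}
We show that the terms with $y_j<-T$ contribute $o(1)$ to $v_a(x_i^l)$. Schur's
complement formula reads
\[
(T-M^l)^{-1}_{aa}=(T-M^{l+1})^{-1}_{aa}+m_l(T)\,|v_a(T)|^2 .
\]
The three resolvent entries here are all of the form (\ref{weyl}), for
different choices of rows. By Proposition~\ref{concentration}, each equals
$T^{-1}\exp(-\Tr PK_b+o(1))$ with the same $b=\chi_-(t/\sqrt T)/(T-t)$. Hence
$v_a(T)=o(1)$. The Paley--Zygmund inequality for the phases gives
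\[
\sum_jq_j^l\,|U_{aj}^{l+1}|^2(T-y_j)^{-2}=o(1)\;.
\]
For $|x_i^l|\le T/2$, sixteen times this sum bounds the conditional variance of
the terms in question.

So (\ref{recursion}) passes to the limit. By downward induction from $l=k-1$,
the variables $U^l_{ai}/\sqrt{c_\Lambda}$ with $a\le k$ converge jointly, and
$k$ is arbitrary.
\end{proof}

\section{The continuum limit}\label{Sec:limit}

We first bound the contribution of the deep eigenvalues to (\ref{spectral}).

\begin{Lemma}\label{tail}
Let $e_a,e_b\le m$, $T\geq C$ and $1/\eps\le k\le T^{1-4\eps}$. Let $I$ be a
subset of $\{i:-2T<x_i\le-T\}$ which depends only on $x$. With $w_i$ as in
Lemma~\ref{deloc}, and with constants independent of $k$ and $m$,
\begin{align}
\Big\|\sum_{x_i>-2T}w_i\Big\|_{2k}&\lesssim m^2c_\Lambda T^{\beta+\eps},\label{near}\\
\Big\|\sum_{i\in I}\sigma_i\sqrt{\xi_i/L}\;U_{ai}\overline{U_{bi}}\Big\|_k&\lesssim m^3c_\Lambda\,k^{1/2}\,T^{-\alpha/2+2\eps}.\label{far}
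\end{align}
\end{Lemma}

\begin{proof}
On the event $x_1\le T$, formula (\ref{weyl}) with $a_1=a$ and $z=2T$ gives
\[
\sum_{x_i>-2T}|U_{ai}|^2\lesssim\exp\Big(-\int b_T\zeta_0\Big).
\]
The right side decreases in $x^1$. By Lemma~\ref{monotone}, applied to $G=M$
and $c=e$, its moments are largest for $a=1$, where (\ref{cLambda}) applies. On
the event $T'<x_1\le2T'$, with $T'=T,2T,\dots$, we use the same bound at the
scale $2T'$. The Cauchy--Schwarz inequality and Proposition~\ref{counting} then
gain a factor $e^{-cT'/k}$. Summing over $T'$ and over the rows proves
(\ref{near}).

For (\ref{far}) we may assume $T\le L$. Let $w$ be the sum in (\ref{near}). On
$\mathcal E_T$, at least $cT^2$ indices $j$ have $x_j>-T/2$, and these satisfy
$x_j\geq x_i+k$ for all $i\in I$. One of them has
$\E[w_j|x]\lesssim T^{-2}\E[w|x]$. Since $|I|\le CT^2$, Lemma~\ref{deloc}
yields
\[
\big\|1_{\mathcal E_T}\max_{i\in I}w_i\big\|_k\lesssim km\,T^{2/k-2}\,\|w\|_k\;.
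\]
We have $|U_{ai}U_{bi}|\le w_i$ and
$(\sum_Iw_i^{4/3})^{3/4}\le w^{3/4}(\max_Iw_i)^{1/4}$. Given $x$, the signs are
independent of $U$. So Lemma~\ref{signs} and H\"older's inequality bound the
contribution of $\mathcal E_T$ by
\[
Ck^{1/2}m^{1/4}\,T^{1/(2k)-1/2}\,\|w\|_k\;.
\]
This is of the required size, because $\beta-\frac12=-\frac\alpha2$. The
complement of $\mathcal E_T$ contributes at most
$C\exp(-cT^{2\eps})\|w\|_{2k}$.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{main}
Let $\theta>0$, $0<\lambda<1/\pi$ and $\mu\geq C_0/(1-\pi\lambda)$. Consider
the real model (\ref{action}) with cut-off $\Lambda$ and bare mass
$m_0^2=-4\lambda L/\theta$, where $L$ is given by (\ref{L}). Fix $Z$ by the
condition $\E\,\Phi_{11}^2=4/\theta$. Then, as $\Lambda\to\infty$:
\begin{enumerate}\itemsep0pt
\item[(i)] $Z=\Lambda^{\alpha+o(1)}$, with $\alpha=\arcsin(\pi\lambda)/\pi$.
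\item[(ii)] The field $\Phi$ converges in law in $\mathcal S'(\R^4)$, and all
its Schwinger functions converge to those of the limit.
\item[(iii)] The limit satisfies $\E\exp|\Phi_{ab}|^p<\infty$ for all $a,b$ and
all $0<p<2/(1-\alpha)$. It is not Gaussian.
\end{enumerate}
\end{Theorem}

\begin{proof}
Put $\hat\Psi=\Psi/(c_\Lambda\sqrt L)$. For fixed $i$ we have $\xi_i/L\to1$.
By Propositions~\ref{eigenvalues} and \ref{eigenvectors}, the contribution of
the first $n$ terms of (\ref{spectral}) to $\hat\Psi$ converges in law. The
remaining terms tend to zero in probability as $n\to\infty$, uniformly in
$\Lambda$. This follows by summing (\ref{far}) over dyadic $T$, since
$\mathcal N(T)$ is tight for each $T$. Hence the entries of $\hat\Psi$ converge
jointly in law.

Let $T_k\asymp k^{1/(1-4\eps)}$ be the smallest scale allowed in
Lemma~\ref{tail}. We use (\ref{near}) above $-T_k$ and (\ref{far}) below. The
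factor $(\xi_1/L)^{1/2}$ tends to $1$ in every $L^k$. We obtain, for
$e_a,e_b\le m$ and large $k$,
\begin{equation}\label{moments}
\limsup_{\Lambda\to\infty}\ \sup_{a,b,m}\ m^{-3}\|\hat\Psi_{ab}\|_k\lesssim
T_k^{\beta+\eps}+k^{1/2}T_k^{-\alpha/2+2\eps}\lesssim k^{\beta+O(\eps)}.
\end{equation}
The polynomial bound in $m$ gives convergence in law in a weighted
$\ell^2$-space of matrices, which embeds continuously in $\mathcal S'(\R^4)$.
It also gives uniform integrability, so all moments converge. The limit does
not depend on $\eps$. So (\ref{moments}) shows that every multiple of an entry
of the limit has a finite exponential moment of each order
$p<1/\beta=2/(1-\alpha)$.

We claim that the limit of $\hat\Psi_{11}$ is not zero. Write $y=x^1$ and
$p_i=|U_{1i}|^2$. By (\ref{weyl}), $\Psi_{11}=\sum_i\sigma_i\sqrt{\xi_i}\,p_i$
is a function of $(x,\sigma,y)$ which is affine in each $y_j$. Replace $y_j$ by
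a copy $y_j'$, conditionally independent given $x,\sigma,x^2$ and the other
$y$'s. The resulting $\Psi_{11}'$ has the same law as $\Psi_{11}$, and
\[
\Psi_{11}-\Psi_{11}'=(y_j-y_j')\sum_i\frac{\sigma_i\sqrt{\xi_i}\,p_i}{y_j-x_i}\;.
\]
The conditional density of $y_j$ is proportional to $e^{(e_1-e_2)y_j}$ on its
interlacing interval. This interval does not degenerate, so $y_j-y_j'$ has an
almost surely non-zero limit. Also $\sum_ip_i/(y_j-x_i)=m_0(y_j)=0$. On the
event $\sigma_1=\dots=\sigma_j\ne\sigma_{j+1}$ we therefore have
\[
-\sigma_1\sum_i\frac{\sigma_i\sqrt{\xi_i}\,p_i}{y_j-x_i}
=\sum_i\frac{\sqrt{y_j+L}-\sigma_1\sigma_i\sqrt{\xi_i}}{y_j-x_i}\;p_i
\geq\frac{\sqrt{y_j+L}\;p_{j+1}}{y_j-x_{j+1}}\;,
\]
because every term of the middle sum is positive. After division by
$c_\Lambda\sqrt L$ the right side has a positive limit. If $\hat\Psi_{11}$
tended to zero, each of these events would thus have limiting probability zero,
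and all signs would agree in the limit. But then the limit of
$|\hat\Psi_{11}|$ would be at least that of $p_1/c_\Lambda$, which is positive.
This proves the claim.

It follows that $Z=\E\,\Psi_{11}^2$ is asymptotic to a positive multiple of
$Lc_\Lambda^2$. By (\ref{cLambda}) this is $\Lambda^{1-2\beta+o(1)}$, which
proves (i). The field $\Phi$ equals $\hat\Psi$ up to a factor with a positive
limit, which proves (ii) and the bound in (iii). Finally, the limit of
$\Phi_{11}$ is symmetric, has positive variance, and has an exponential moment
of some order $p>2$. No Gaussian variable has these properties.
\end{proof}

We close with some comments on the result.

\begin{itemize}
\item The coupling $\lambda$ in (\ref{action}) is held fixed while the cut-off
is removed. This is a non-perturbative form of the vanishing of the
$\beta$-function found in \cite{DGMR}.

\item The exponent $\alpha$ is the one by which the planar solution lowers the
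spectral dimension to $4-2\alpha$ \cite{GHW2}. The non-planar contributions do
not change it. Likewise, the planar system (\ref{system}) suffices to
renormalize the mass of the full model.

\item The condition $\lambda<1/\pi$ and the lower bound on $\mu$ enter only
through Proposition~\ref{curve}. The theorem says nothing about larger
couplings, smaller masses, or frequencies other than the self-dual one. We have
not studied the relation of the limit to its perturbation series, and we make
no claim about reflection positivity.
\end{itemize}

\end{document}
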